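\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{con}{Construction}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\SL}{\mathsf{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DT}{\mathsf{DTIME}}
\newcommand{\NT}{\mathsf{NTIME}}
\newcommand{\ST}{\Sigma_2\mathsf{TIME}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\p}{\mathcal{P}}

\title{Segregators in pushdown graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How many vertices must be deleted from an $N$-vertex computation graph with $r \geq 3$ stacks
so that every vertex is left with few ancestors?
We show that the worst-case answer is $N/(\log\log N)^{\Theta(1/r)}$.
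The lower bound is built from the monotone expanders of Bourgain and Yehudayoff.
The upper bound improves the $O(N/\log^* N)$ bound of Paul, Pippenger, Szemer\'edi and Trotter,
and implies that nondeterministic linear time is not contained
in deterministic time $n (\log\log n)^{o(1)}$.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

The run of a Turing machine can be recorded as a directed acyclic graph.
Vertices are periods of time, and an edge says that one period reads what another one wrote.
A tape behaves like a pair of stacks, so these graphs are special,
and a way to decompose them is a way to simulate the machine.
This is how Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST} proved that
nondeterministic linear time is stronger than deterministic linear time.
Here we determine how far their decomposition can be improved.

Consider graphs on $\{1,\ldots,N\}$ in which every edge is directed from its smaller end to its larger end.
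Edges $(u,v)$ and $(u',v')$ {\em cross} if $u<u'<v<v'$.
An {\em $r$-pushdown graph} consists of the {\em spine} edges $(v,v+1)$
and $r$ families of pairwise non-crossing edges,
where a vertex has at most one incoming edge in each family.
A vertex $u$ is an {\em ancestor} of $v$ if there is a directed path, possibly trivial, from $u$ to $v$.
A set $J$ of vertices is an {\em $M$-segregator} of $G$
if every vertex of $G-J$ has at most $M$ ancestors in $G-J$.
Denote by $s_r(N,M)$ the least $s$ so that every $r$-pushdown graph with $N$ vertices
has an $M$-segregator of size at most $s$.

The segregator theorem of \cite{PPST} states that, for fixed $r$,
both $M$ and $s_r(N,M)$ can be taken to be $O(N/\log^* N)$.
To our knowledge, this bound has not been improved since 1983.

\setcounter{theorem}{-1}
\begin{theorem}
\label{thm: main}
For every $r \geq 3$ there is $c>0$ so that for all large $N$
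and all $M$ with $2^{(\log N)^{2/3}} \leq M \leq cN$,
$$\frac{N}{(\log\log N)^{20/r}} \leq s_r(N,M) \leq \frac{N}{(\log\log N)^{1/(5r)}} .$$
\end{theorem}

We do not determine the best constant in the exponent.
The assumption $r \geq 3$ is necessary:
$2$-pushdown graphs are planar, so $s_2(N,M) = O(N/\sqrt{M})$ by \cite{LT}.

The upper bound improves the separation between determinism and nondeterminism.

\begin{theorem}
\label{thm: sep}
There is a language in $\NT(n)$ that no deterministic multitape Turing machine
decides in time $n(\log\log n)^{o(1)}$.
\end{theorem}

For example, $\NT(n) \not\subset \DT(n \log\log\log n)$.
The gaps obtained in \cite{PPST}, and in the refinements of Gupta \cite{Gu} and Santhanam \cite{Sa},
are powers of $\log^* n$.
Santhanam also showed that $\DT(n\log n) \neq \NT(n \log n)$ would follow
if pushdown graphs had $o(N)$-segregators of size $o(N/\log N)$.
The lower bound in Theorem~\ref{thm: main} refutes this hypothesis, already for three stacks.
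It is a limit on segregators, of course, and not on the separation itself.

The idea we take from Bourgain and Yehudayoff \cite{BY}
is that a bounded number of order-preserving maps can expand.
They obtain such maps from the M\"obius action of $\SL_2(\R)$.
Their theorem implies that pushdown graphs need not have small undirected separators,
a question studied by Galil, Kannan and Szemer\'edi \cite{GKS}; see \cite{DW,DSW}.
Segregators are a different matter, since they ignore paths that go backwards in time.
A single bipartite expander, for instance, has bounded depth and needs no deletions at all.
Monotone expansion is the basis of our lower bound.
The upper bound does not use it.

The upper bound is really a statement about depth:
for every $\varepsilon>0$, deleting $\varepsilon N$ vertices from an $r$-pushdown graph
leaves depth bounded in terms of $r$ and $\varepsilon$ only.
Valiant \cite{V} proved such a statement for series-parallel graphs,
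and Schnitger \cite{Sc} showed that it fails for general graphs of bounded degree.

The proof of Theorem~\ref{thm: main} has the following parts.

{\em Linking lists.}
Two lists, stored on two stacks, can be merged along any increasing map in one pass.
A monotone expander between the lists therefore costs a constant number of steps per entry.
Along a chain of such links, sets of ancestors grow exponentially,
even if a small fraction of every list is deleted.
So a chain of $\log N$ links connects most of its first list to most of its last list.

{\em Protecting the chain.}
The chain can be cut by deleting one list.
To prevent this, place over it a binary tree of bypasses whose widths double at each level.
The tree has about $\log\log N$ levels, and this is the source of the double logarithm.
With more stacks, one can also bypass many levels at once, which improves the exponent to $O(1/r)$.

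{\em Deleting vertices.}
The edges of one link all pass over a common moment of time, so a directed path uses at most one of them.
This suggests treating a link as a single object.
We show that the edges of every pushdown graph can be grouped into such objects
so that the graph of objects has tree-width $O(r)$.
Long paths in a graph of bounded tree-width are cheap to destroy.

\section{The size of a segregator}

\begin{notation}
Logarithms are in base two.
We write $x \lesssim y$ for $x = O(y)$, and $x \sim y$ when $x \lesssim y$ and $y \lesssim x$.
Implied constants may depend on the number of stacks or tapes, and on the machine being simulated.
\end{notation}

The upper bound comes from the following theorem, proved in Section~\ref{sec: upper}.

\begin{thm}
\label{thm: depth}
Let $G$ be an $r$-pushdown graph with $N$ vertices, and let $a \geq 2$ be an integer.
There is a set $J$ of at most $24 r^2 N/a$ vertices so that
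every directed path in $G-J$ has fewer than $2^{a^{4r+2}}$ edges.
\end{thm}

\begin{cor}
\label{cor: seg}
For large $N$, every $r$-pushdown graph with $N$ vertices has an $(r+1)^{\sqrt{\log N}}$-segregator
of size $\lesssim N/(\log\log N)^{1/(4r+2)}$.
\end{cor}

\begin{proof}
Let $a$ be the largest integer with $a^{4r+2} \leq \frac12 \log\log N$.
Paths in $G-J$ have fewer than $\sqrt{\log N}$ edges, and in-degrees are at most $r+1$.
\end{proof}

The lower bound comes from the next two theorems, proved in Sections~\ref{sec: programs} and~\ref{sec: many}.

\begin{thm}
\label{thm: three}
There is $c>0$ so that $s_3(N,cN) \gtrsim N/\log\log N$ for all large $N$.
\end{thm}

\begin{thm}
\label{thm: many}
For every integer $t \geq 1$ there is $c>0$ so that for all large $N$,
$$s_{2t+9}(N,cN) \gtrsim \frac{N}{(\log\log N)^{1/t} \log\log\log N} .$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
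The function $s_r(N,M)$ is non-decreasing in $r$ and non-increasing in $M$.
The upper bound follows from Corollary~\ref{cor: seg}, as $4r+2<5r$.
For $r<20$, the lower bound follows from Theorem~\ref{thm: three}.
For $r \geq 20$, use Theorem~\ref{thm: many} with $t = \lfloor (r-9)/2 \rfloor \geq r/4$.
\end{proof}

\section{Depth reduction via tree-width}
\label{sec: upper}

A {\em gap} is the space between two consecutive vertices.
Call a pushdown graph {\em simple} if every vertex lies on at most one non-spine edge.
The first lemma groups the edges according to a gap that they pass over.

\begin{lemma}
\label{lem: classes}
Let $G$ be a simple $r$-pushdown graph.
One can assign to every edge $e$ a gap $\gamma(e)$ between its ends, called its class, so that the following holds.
Let $H$ be the graph on the gaps in which two distinct gaps are adjacent
if they are the classes of two edges with a common end.
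Then $H$ has tree-width at most $4r+2$.
\end{lemma}

The second lemma is a form of a theorem of Dvo\v{r}\'ak and Sereni \cite{DS}.
We include its proof, which is short.

\begin{lemma}
\label{lem: fragile}
Let $H$ have tree-width at most $\tau$, and let $a \geq 2$ be an integer.
There is a random set $X$ of vertices that contains each vertex with probability at most $\tau/a$,
so that every path in $H-X$ has fewer than $2^{a^\tau}$ vertices.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm: depth}]
First make $G$ simple.
Replace each vertex by a segment of the spine with one vertex for each incident non-spine edge
(or a single vertex if there are none).
Within a segment, put the incoming edges first, and then the outgoing edges from longest to shortest.
Each family remains non-crossing.
The new graph $G'$ has at most $rN$ non-spine edges and at most $(2r+1)N$ vertices,
hence at most $4rN$ edges.

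Apply the two lemmas to $G'$, with $\tau = 4r+2 \leq 6r$.
For some outcome of $X$, at most $24r^2N/a$ edges of $G'$ have their class in $X$.
Let $J$ consist of the vertices of $G$ whose segments contain the head of such an edge.

A directed path in $G-J$ gives a directed path in $G'$, at least as long, with no class in $X$.
The edges of a directed path pass over disjoint sets of gaps, so their classes are distinct.
Consecutive classes are adjacent in $H$.
The classes thus form a path in $H-X$, and there are fewer than $2^{a^\tau}$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: classes}]
We split the set of vertices recursively.
An interval $I$ with at least two vertices is split at a gap $\gamma_I$, chosen below,
into a left child and a right child.
This produces a binary tree of intervals whose leaves are the single vertices.
The class of an edge is the gap at which its two ends are first separated.

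A {\em boundary edge} of $I$ is an edge with exactly one end in $I$.
Its class is known by the time $I$ is formed.
Fix one of the $r$ families and one class,
and consider the boundary edges of $I$ of that family and class.
If there are any, call the smallest interval containing their ends in $I$ a {\em run} of $I$.

\begin{claim}
Runs of $I$ that belong to the same family are disjoint.
\end{claim}

\begin{proof}
Let $u<u'<u''$ in $I$ be ends of boundary edges of one family, with other ends $v,v',v''$.
Suppose that the edges at $u$ and $u''$ have the same class $\gamma_A$.
By symmetry, assume that $I$ lies in the left child of $A$.
Then $v$ and $v''$ lie in the right child of $A$.
The edge at $u'$ does not cross $(u,v)$, so it leaves $I$ to the right and $v'<v$.
It does not cross $(u'',v'')$, so $v''<v'$.
Hence $v'$ lies in the right child of $A$, and the edge at $u'$ has class $\gamma_A$ too.
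\end{proof}

We choose the gaps so that every interval of the tree has at most $4r$ runs.
The root has none.
Suppose that $I$ has $\rho \leq 4r$ runs.
Since $G$ is simple, they start at distinct vertices.
If $\rho \geq 2$, split $I$ immediately after the start of run number $\lceil \rho/2 \rceil$ from the left.
Otherwise split it anywhere.
By the claim, at most $r$ runs meet both children.
So each child meets at most $\rho/2+r$ runs of $I$.
A run of a child either comes from one of these, or has class $\gamma_I$.
There are at most $r$ runs of the second kind,
so each child has at most $\rho/2+2r \leq 4r$ runs.

Let the bag of $I$ consist of the classes of its boundary edges, together with $\gamma_I$ if $I$ is not a leaf.
At most two boundary edges are spine edges, so a bag has at most $4r+3$ elements.
The gap $\gamma_A$ lies in the bag of $A$,
in the bags of those descendants of $A$ that contain an end of an edge of class $\gamma_A$, and in no other bag.
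These intervals form a subtree.
If two edges have a common end $v$, both of their classes lie in the bag of $\{v\}$.
The bags therefore form a tree decomposition of $H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: fragile}]
Use induction on $\tau$.
For $\tau=0$ take $X=\emptyset$.
For $\tau \geq 1$, we may assume that $H$ is connected, and, by adding edges, that it is chordal.
Let $L_i$ be the set of vertices at distance $i$ from a fixed vertex.
The layers have two properties.

(i) The graph $H[L_i]$ has tree-width at most $\tau-1$.
This is clear for $i=0$.
For $i \geq 1$, contracting the earlier layers produces a vertex adjacent to all of $L_i$.

(ii) If distinct $u,v \in L_i$ are joined by a path whose interior lies in later layers, then they are adjacent.
Otherwise, take a shortest such path, and a shortest path from $u$ to $v$ whose interior lies in earlier layers.
Together they form an induced cycle of length at least four.

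By (i), induction gives a random set $X_i \subset L_i$ for each $i$.
Let $X$ be the union of all the sets $X_i$ and of all the layers whose index lies in a uniformly random residue class modulo $a$.
A vertex is in $X$ with probability at most $(\tau-1)/a+1/a$.

Set $P = 2^{a^{\tau-1}}$.
We show by induction on $j$ that a path in $H-X$ that stays within $j$ consecutive layers has at most $P^j-1$ vertices.
By (ii), its vertices in the first of these layers form a path, so there are at most $P-1$ of them.
The other vertices form at most $P$ paths within $j-1$ layers.
The total is at most $P-1+P(P^{j-1}-1) = P^j-1$.
Finally, every path in $H-X$ stays within $a$ consecutive layers.
\end{proof}

\section{Three stacks}
\label{sec: programs}

It is convenient to describe pushdown graphs by programs.
An {\em $r$-stack program} is a sequence of steps, each of which handles one {\em token}.
A step creates a token on top of a stack, moves it from the top of one stack to the top of another,
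or removes it from the top of a stack.
The graph $G$ of the program has the steps as vertices.
Besides the spine, it has an edge from each step that puts a token on a stack to the step that takes that token off.
This is an $r$-pushdown graph with degrees at most four.

When a step handling $u$ is immediately followed by a step handling $v$,
the program may {\em declare an arc} from $u$ to $v$.
Our programs always declare the arcs entering a token before the arcs leaving it.

Given a set $J$ of steps, say that a token is {\em hit} if one of its steps is in $J$.
At most $|J|$ tokens are hit.
The steps of one token form a directed path in $G$, and a declared arc is a spine edge.
So a path of arcs from $u$ to $v$ that avoids the hit tokens yields a directed path in $G-J$.
It may start at any step of $u$ before the arcs leaving $u$,
and end at any step of $v$ after the arcs entering $v$.

A {\em hub of width $w$} is a $3$-stack program that replaces $w$ tokens on top of the first stack, the inputs,
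by $w$ new tokens, the outputs, and has the following property.
For every set $R$ of tokens, one can discard at most $32|R|$ inputs and at most $32|R|$ outputs,
including those in $R$, so that every remaining input reaches every remaining output by a path of arcs avoiding $R$.
Hubs are stack versions of Valiant's grates \cite{V,Sc} and of the ST-robust graphs of Blocki and Cinkoske \cite{BC}.

\begin{thm}
\label{thm: hub}
For every power of two $w \geq 64$, there is a hub of width $w$ with $\lesssim w \log\log w$ steps.
\end{thm}

The theorem is proved in Section~\ref{sec: hub}.

\begin{proof}[Proof of Theorem~\ref{thm: three}]
Create $w$ tokens on the first stack.
Right after creating a token, move it to the second stack and back $\lceil \log\log w \rceil$ times.
Then run a hub on these tokens.
Let $w$ be the largest power of two for which this takes at most $N$ steps,
and extend the spine to length $N$.
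Then $N \sim w\log\log w$.

Let $|J| \leq w/64$.
At least half of the inputs and half of the outputs are not discarded.
In $G-J$, the last step of a remaining output has among its ancestors all the initial moves of all the remaining inputs.
It therefore has $\gtrsim w \log\log w \sim N$ ancestors.
\end{proof}

\section{Hubs via monotone expansion}
\label{sec: hub}

Below, a {\em monotone map} is a strictly increasing partial map between two ordered sets.

\begin{thm}[Bourgain and Yehudayoff \cite{BY}]
\label{thm: BY}
There are constants $d$ and $c_0>0$ so that for every $m$
there are monotone maps $f_1,\ldots,f_d$ from $\{1,\ldots,m\}$ to itself with
$\left| \bigcup_i f_i(S) \right| \geq (1+c_0)|S|$
whenever $|S| \leq m/2$.
\end{thm}

\subsection{Linking two bundles}

A {\em bundle} is a list of tokens whose size, or width, is a power of two.
It is stored on a stack in increasing order from bottom to top.
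For a subset $X$ of a bundle, denote by $\mu(X)$ its density in that bundle.

\begin{lemma}
\label{lem: link}
Let $U,V$ be the top two bundles of the first stack, with $V$ above $U$,
and assume that their widths differ by a factor of at most two.
There is a $3$-stack program with $\lesssim |U|+|V|$ steps that restores the stacks
and declares arcs from $U$ to $V$ with the following property.
There is a random arc $(u,v)$, with $u$ uniform in $U$ and $v$ uniform in $V$,
so that for all $X \subset U$ and $Y \subset V$,
\begin{align}
\label{eqn: mix}
\big| \Pr[u \in X, v \in Y] - \mu(X)\mu(Y) \big| \leq \tfrac{1}{16} \sqrt{\mu(X)\mu(Y)} .
\end{align}
\end{lemma}

We call this operation {\em linking} $U$ to $V$.

\begin{proof}
Let $m = \min\{|U|,|V|\}$.
Join $x$ to $f_i(x)$ for all $x$ and $i$, with the maps of Theorem~\ref{thm: BY}.
This undirected multigraph has degrees at most $2d$,
and at least $c_0|S|$ edges leave every set $S$ of size at most $m/2$.
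By the discrete Cheeger inequality (see \cite{HLW}),
the walk that crosses each incident edge with probability $1/(4d)$, and otherwise stays put,
has non-negative eigenvalues and a spectral gap bounded away from zero.
So a constant power $A$ of its matrix has norm at most $1/16$ on vectors with sum zero.
Inverses and compositions of monotone maps are monotone.
Hence the support of $A$ is a union of a constant number of monotone maps.

Divide each of $U,V$ into $m$ equal consecutive parts, of size one or two.
Choose $(i,j)$ with probability $A_{i,j}/m$,
and then choose $u$ uniformly in part $i$ of $U$ and $v$ uniformly in part $j$ of $V$.
Applying the norm bound to the averages of ${\bf 1}_X$ and ${\bf 1}_Y$ over the parts gives \eqref{eqn: mix}.
The possible pairs $(u,v)$ still form a union of a constant number of monotone maps.

It remains to declare these arcs.
Move $V$ to the third stack and $U$ to the second, so that each has its smallest token on top.
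For each of the monotone maps $f$, do the following.
Move all the tokens of $U$ and $V$ to the first stack,
interleaving the two bundles so that $f(u)$ is moved immediately after $u$ whenever $f(u)$ is defined.
This is possible because $f$ is increasing.
Then return the tokens of $U$ to the second stack and those of $V$ to the third.
After the last map, move $U$ and then $V$ to the first stack.
\end{proof}

Returning $V$ before $U$ at the end exchanges the two bundles.
So we can also exchange the top two bundles, or remove either of them, in $\lesssim |U|+|V|$ steps.

We use two consequences of \eqref{eqn: mix}.
Both remain true with the roles of $X$ and $Y$ exchanged.
\begin{enumerate}
\item[(a)] If $\Pr[u \in X, v \in Y] \geq \mu(Y)/2$ and $\mu(X) \leq 1/4$, then $\mu(X) \geq 16\mu(Y)$.
Indeed, $\mu(Y)/4 \leq \frac{1}{16}\sqrt{\mu(X)\mu(Y)}$.
\item[(b)] If $\mu(X),\mu(Y) \geq 1/4$, then there is an arc from $X$ to $Y$.
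\end{enumerate}

\subsection{A damaged chain}

A {\em chain} is a sequence of distinct bundles, each linked to the next.
The following lemma says that a long chain tolerates a constant fraction of damage in every bundle.
Its proof adapts the fault propagation argument of Leighton and Maggs \cite{LM}.

\begin{lemma}
\label{lem: chain}
Let $B_0,\ldots,B_m$ be a chain with $m \geq \log |B_m|$.
Let $R$ be a set of tokens with density at most $1/8$ in each $B_i$.
There is $Z \subset B_m$, containing $R \cap B_m$, with $|Z| \leq |R|$ and $\mu(Z) \leq 1/4$, so that
every $v \in B_m \setminus Z$ is reached from at least a quarter of $B_0$ by paths of arcs avoiding $R$.
The same holds with all arcs reversed.
\end{lemma}

\begin{proof}
Set $Z_0 = R \cap B_0$.
For $i \geq 1$, with $(u,v)$ the random arc from $B_{i-1}$ to $B_i$, set
$$Y_i = \{ y \in B_i : \Pr[u \in Z_{i-1} \mid v=y] > 1/2 \}
\quad \text{and} \quad Z_i = Y_i \cup (R \cap B_i).$$
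If $\mu(Z_{i-1}) \leq 1/4$, then (a) gives $\mu(Y_i) \leq \mu(Z_{i-1})/16$.
By induction, $\mu(Z_i) \leq 1/4$ for all $i$.
Consecutive widths differ by a factor of at most two, so
$|Z_i| \leq |R \cap B_i| + |Z_{i-1}|/8$.
Thus $Z=Z_m$ satisfies $|Z| \leq |R|$.

Let $Y \subset B_i \setminus Z_i$, and let $X$ be the set of tokens of $B_{i-1} \setminus Z_{i-1}$ that have an arc to $Y$.
As $Y$ is disjoint from $Y_i$, we have $\Pr[u \in X, v \in Y] \geq \mu(Y)/2$.
By (a),
$$\mu(X) \geq \min\{1/4, 16\mu(Y)\}.$$
Start from a single token of $B_m \setminus Z$ and apply this $m$ times.
\end{proof}

\subsection{Proof of hub theorem}

\begin{con}
Let $L$ be the least power of two with $L \geq 4\log w$, so that $L \leq w$.
Take a complete binary tree with $L$ leaves.
A node $I$ at depth $j$ has width $w/2^j$, and has two bundles $I^-,I^+$ of this width.
The inputs and the outputs are the two bundles of the root.
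The links are $I^- \to I^+$ for every node $I$, and
$$I^- \to I_0^-, \qquad I_0^+ \to I_1^-, \qquad I_1^+ \to I^+$$
for every node $I$ with children $I_0,I_1$.
\end{con}

\begin{proof}[Proof of Theorem~\ref{thm: hub}]
The program of a node $I$ replaces $I^-$, on top of the first stack, by $I^+$.
For a leaf, create $I^+$, link $I^-$ to it, and remove $I^-$.
For an inner node, do the following.
\begin{enumerate}
\item Create $I_0^-$, link $I^-$ to it, and run the program of $I_0$.
\item Create $I_1^-$, link $I_0^+$ to it, remove $I_0^+$, and run the program of $I_1$.
\item Create $I^+$, link $I_1^+$ to it, and remove $I_1^+$.
\item Link $I^-$ to $I^+$, and remove $I^-$.
\end{enumerate}
Only the top two bundles are ever involved.
Each level of the tree costs $\lesssim w$ steps, and there are $1+\log L \lesssim \log\log w$ levels.

Let $R$ be a set of tokens.
If $|R| \geq w/32$, discard all inputs and outputs.
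Otherwise, call a node {\em damaged} if $R$ has density more than $1/8$ in one of its bundles.
The widths of the damaged nodes sum to at most $8|R|<w/4$.
In particular, the root is not damaged.

For an undamaged node $I$, define a chain from $I^-$ to $I^+$ recursively.
If $I$ is a leaf or has a damaged child, the chain is $I^-,I^+$.
Otherwise it consists of $I^-$, the chain of $I_0$, the chain of $I_1$, and $I^+$.
Only undamaged nodes are used.
A leaf that is missed by the chain of the root lies below the parent of a damaged node.
The missed leaves thus have total width less than $w/2$.
So the chain of the root visits at least $L/2$ leaves, and has at least $L$ bundles.

Cut this chain at a middle link $U \to V$.
Each part has at least $L/2-1 \geq \log w$ links.
Apply Lemma~\ref{lem: chain} to the second part, and its reversed form to the first part.
After discarding at most $|R|$ inputs and $|R|$ outputs,
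every remaining input reaches a quarter of $U$,
and every remaining output is reached from a quarter of $V$, avoiding $R$.
By (b), there is an arc between these two quarters.
\end{proof}

\section{Many stacks}
\label{sec: many}

Fix $t \geq 1$.
Let $a$ be a large integer, and set $h = a^t$.
Theorem~\ref{thm: many} is obtained by expanding the following graph, in which long paths are hard to destroy.

\begin{lemma}
\label{lem: core}
There is a $(2t+5)$-pushdown graph $G_1$ with $n \sim h 2^h \log h$ vertices and degrees at most four
so that the following holds.
If $|J| \leq 2^{-16} h 2^h/a$, then some vertex of $G_1-J$ has $\gtrsim n$ ancestors in $G_1-J$
and starts a directed path in $G_1-J$ with at least $2^{h/2}$ edges.
\end{lemma}

We twice use the following way of {\em gluing} programs.
Let $D$ be a multigraph on an ordered set, with edges directed forward and divided into $q$ non-crossing families.
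Suppose that each edge carries a list of tokens,
and that each vertex has a $3$-stack program that replaces, on the first stack,
the lists of its incoming edges by those of its outgoing edges.
Give each family a storage stack of its own, and run the programs from left to right.
After the program of a vertex, move its outgoing lists to their storage stacks, longest edges first.
Before the program of a vertex, move its incoming lists to the first stack.
They are on top of their storage stacks because the families are non-crossing,
and the two moves restore the order within each list.
The result is a $(q+3)$-stack program, with two additional steps for each token on an edge.
In both applications, the program of a vertex can accept and produce its lists in whichever order this requires.

\begin{proof}[Proof of Theorem~\ref{thm: many}]
Let $a$ be the least integer with $2^{h/2} \geq \log N$.
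Then $a \lesssim (\log\log N)^{1/t}$ and $n = (\log N)^{O(1)}$.
Give each vertex $v$ and each edge $e$ of $G_1$ a bundle, $B_v$ or $B_e$, of width $W$.
The program of $v$ creates $B_v$, links the bundles of the incoming edges to $B_v$ and removes them,
creates the bundles of the outgoing edges and links $B_v$ to them, and removes $B_v$.
This takes $\sim W$ steps.
Counting the spine, $G_1$ has $2t+6$ non-crossing families, so gluing gives a $(2t+9)$-stack program.
Let $W$ be the largest power of two for which it has at most $N$ steps, and extend the spine to length $N$.
Then $N \sim nW$.

Let $J$ be a set of steps with
$$|J| \leq 2^{-20} \, \frac{W h 2^h}{a} \sim \frac{N}{a \log h}.$$
Call a vertex $v$ of $G_1$ {\em spoiled} if more than an eighth of $B_v$,
or of $B_e$ for an edge $e$ at $v$, is hit.
The set $J_1$ of spoiled vertices has size at most $16|J|/W$.
So Lemma~\ref{lem: core} gives a vertex $u$ and a path from $u$ in $G_1-J_1$.
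The bundles along this path form a chain with at least $2^{h/2} \geq \log W$ links.
By Lemma~\ref{lem: chain}, some token $z$ is reached from a quarter of $B_u$, avoiding hit tokens.

Suppose that $U$ is linked to $V$, that a quarter of $V$ reaches $z$, and that at most an eighth of $U$ is hit.
By (b), more than three quarters of $U$ have an arc into that quarter of $V$.
So at least a quarter of $U$ reaches $z$, avoiding hit tokens.
By induction, a quarter of $B_v$ reaches $z$ for every ancestor $v$ of $u$ in $G_1-J_1$.
The last step of $z$ thus has $\gtrsim nW \sim N$ ancestors after $J$ is deleted.
\end{proof}

\subsection{Bypassing many levels}

To prove Lemma~\ref{lem: core}, we first allow large degrees.

\begin{con}
Take a complete binary tree of height $h$, and denote by $|I|$ the number of leaves below a node $I$.
The multigraph $D$ has vertices $I^-,I^+$ for every node $I$, with $I^-=I^+$ for a leaf.
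They are ordered by the times at which a depth-first search enters and leaves the nodes.

For $0 \leq i \leq t$, a {\em pair of order $i$} consists of a node $I$ of height $(j+1)a^i$, for an integer $j \geq 0$,
and a descendant $I'$ of height $ja^i$.
Its weight is $a^i|I'|$.
Put this many parallel edges from $I^-$ to $I'^-$, and this many from $I'^+$ to $I^+$.
In addition, for the children $I_0,I_1$ of every inner node, put $|I_0|$ {\em lateral} edges from $I_0^+$ to $I_1^-$.
\end{con}

The edges $(I^-,I'^-)$ of a fixed order form a non-crossing family.
Indeed, those with the same $I$ have a common tail, and those from different nodes of equal height are disjoint.
An edge that starts at a lower node lies between $K^-$ and $K^+$ for some node $K$ of the same height as $I'$,
and neither $I^-$ nor $I'^-$ is strictly between these.
The same holds for the edges $(I'^+,I^+)$.
Lateral edges join consecutive vertices, and cross nothing.
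So $D$ has $2t+2$ non-crossing families.
The pairs of each order have total weight $h2^h$, so $D$ has $\sim h 2^h$ edges.
Denote the root by $O$.

\begin{claim}
\label{clm: robust}
After deleting at most $2^{-9} h 2^h/a$ edges from $D$,
there is still a directed path from $O^-$ to $O^+$ through at least $2^{h/2}$ leaves.
\end{claim}

\begin{proof}
Say that a pair $(I,I')$ is {\em cut} if all its edges $(I^-,I'^-)$ are deleted, or all its edges $(I'^+,I^+)$ are deleted,
or it has order zero and all the lateral edges between the children of $I$ are deleted.
The cut pairs have total weight at most $2^{-8}h2^h/a$.

A {\em span} of order $i$ is a set $\{ja^i+1,\ldots,(j+1)a^i\} \subset \{1,\ldots,h\}$.
The spans form an $a$-ary tree under inclusion.
A span and a leaf $\ell$ determine a pair, namely the ancestors of $\ell$ at heights $(j+1)a^i$ and $ja^i$.
Say that the span is cut for $\ell$ if this pair is cut.
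Let $\cost(\ell)$ be the total length of the spans that are cut for $\ell$.
The sum of $\cost(\ell)$ over all leaves is the total weight of the cut pairs.
So at least $2^{h-1}$ leaves satisfy $\cost(\ell) \leq h/(100a)$.

Fix such a leaf.
The span $\{1,\ldots,h\}$ is not cut for it, so every cut span has a parent.
Let $\p(\ell)$ consist of the maximal spans among the parents of cut spans.
Its members are disjoint and have total length at most $a \cdot \cost(\ell) \leq h/100$.
By maximality, they are not cut for $\ell$.
Neither are the spans of length one that $\p(\ell)$ does not cover.

The $x$-th {\em digit} of $\ell$ tells whether its ancestor at height $x-1$ is a left or a right child.
The {\em pattern} of $\ell$ consists of $\p(\ell)$ and the digits of $\ell$ at the positions that $\p(\ell)$ covers.
To specify a pattern, give the covered positions, and for each of them its digit and whether it starts a span of $\p(\ell)$.
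The number of patterns is therefore at most
$$\sum_{j \leq h/100} \binom{h}{j} 4^j \leq (400e)^{h/100} \leq 2^{h/8}.$$
So there is a set $\Lambda$ of at least $2^{h/2}$ leaves with a common pattern.
Partition $\{1,\ldots,h\}$ into the spans of their common family $\p$ and spans of length one.
None of these is cut for a leaf in $\Lambda$.

Let $I$ be a node with a leaf of $\Lambda$ below it,
whose height is zero or the top of a span of the partition.
We show, by induction on the height, that a path from $I^-$ to $I^+$ visits all leaves of $\Lambda$ below $I$.
This is trivial at height zero.
Otherwise, consider the pairs $(I,I')$ determined by that span and these leaves.
If there is only one, use $I^- \to I'^-$, the path of $I'$, and $I'^+ \to I^+$.
This is always the case for a span in $\p$, since the digits there are fixed.
In the remaining case the span has length one, and both children of $I$ occur.
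Then use $I^- \to I_0^-$, the path of $I_0$, a lateral edge, the path of $I_1$, and $I_1^+ \to I^+$.
\end{proof}

\subsection{Reducing the degrees}

We replace the vertices of $D$ by hubs, as is done with ST-robust graphs in \cite{BC}.

\begin{proof}[Proof of Lemma~\ref{lem: core}]
Let each edge of $D$ carry one token.
The program of a vertex is a hub whose width is the least power of two that is at least $64$ and at least the degree of the vertex.
Missing inputs are created before the hub, and surplus outputs are removed after it.
The vertex $O^-$ has no incoming edges and at least $h2^h$ outgoing ones.
Right after creating each input of its hub, move that token to the second stack and back $\lceil \log h \rceil$ times.
Glue these programs, and let $G_1$ be the graph of the resulting $(2t+5)$-stack program.
All widths are $\lesssim h2^h$, so Theorem~\ref{thm: hub} gives $n \sim h2^h \log h$.

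Let $|J| \leq 2^{-16}h2^h/a$.
In each hub, discard inputs and outputs according to the hit tokens of that hub.
A token belongs to at most two hubs, so at most $128|J| \leq 2^{-9}h2^h/a$ tokens are discarded.
Delete the edges of $D$ whose tokens are discarded, and let $e_1,\ldots,e_m$ be the path given by Claim~\ref{clm: robust}.
Then $m > 2^{h/2}$.
Let $u_i$ be the step that moves the token of $e_i$ to its storage stack.
By the hub property, $G_1-J$ has a directed path through $u_1,\ldots,u_m$.
In the hub of $O^-$, at least half of the inputs remain, and each of them reaches the token of $e_1$.
Their initial moves are $\gtrsim h2^h\log h \sim n$ ancestors of $u_1$.
\end{proof}

\section{Determinism versus nondeterminism}
\label{sec: time}

The passage from segregators to Theorem~\ref{thm: sep} follows \cite{PPST},
with two quantifiers as in \cite{Gu}.
We give the details, since the saving now depends on the number of tapes.
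As usual, $\ST(T)$ is the class of languages decided in time $O(T)$ by a multitape machine
that first guesses existentially and then branches universally.

\begin{thm}
\label{thm: speedup}
Let $T(n) \geq n$ be computable in binary from $1^n$ in time $O(n)$.
A language decided by a deterministic $k$-tape machine in time $O(T)$ is in
$$\ST\left( n + T/(\log\log T)^{1/(8k+2)} \right).$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm: sep}]
Call a deterministic machine {\em fast} if its running time is $O(n(\log\log n)^\delta)$ for every $\delta>0$.
Suppose that every language in $\NT(n)$ has a fast machine.

We use the time hierarchy for two quantifiers, as in \cite{PPST}:
there is $L \in \ST(n^2)$ whose complement is not in $\ST(T')$ for any $T' = o(n^2)$.
(This is the usual diagonalization.
It applies because the number of tapes can be made a fixed constant at linear cost \cite{BGW,PPR}.)

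There is a language $K$, whose complement is in $\NT(n)$, so that $x \in L$
if and only if $(x,y) \in K$ for some $y$ of a prescribed length $O(|x|^2)$.
By assumption, $K$ has a fast machine.
Let $P$ be the nondeterministic machine that guesses $y$ and runs that fast machine.
The language
$$L' = \{ x \#^m : P \text{ accepts } x \text{ within } m \text{ steps} \}$$
is in $\NT(n)$, so it has a fast machine too, say with $k-2$ tapes.
The number $k$ is now fixed.
Set $\delta = 1/(4(8k+2))$.

To decide whether $x \in L$, where $|x|=n$, write down $x\#^m$ for a suitable $m \sim n^2(\log\log n)^\delta$,
and run the machine for $L'$.
This uses $k$ tapes and time $O(n^2 (\log\log n)^{2\delta})$.
Apply Theorem~\ref{thm: speedup} to the complement of $L$, with $T \sim n^2(\log\log n)^{2\delta}$.
It places the complement in $\ST(n^2/(\log\log n)^{2\delta})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: speedup}]
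Multiplying $T$ by a constant, assume that the machine halts within $T$ steps, and idles afterwards.
Set $N = 2^{\lceil \sqrt{\log T} \rceil}$ and $b = \lceil T/N \rceil$.
Divide time into $N$ {\em epochs} of $b$ steps, and each tape into blocks of $b$ cells.
The {\em window} of an epoch on a tape consists of the block where the head starts that epoch and the two adjacent blocks.
The head stays in the window during the epoch.
From one epoch to the next, the window moves by at most one block.

Define a graph $G$ on the epochs.
Besides the spine, it has an edge $(i,j)$ whenever a block leaves a window after epoch $i$ and next enters it at epoch $j$.
The blocks on one side of one window leave and return in last-in first-out order.
So $G$ is a $2k$-pushdown graph.
By Corollary~\ref{cor: seg}, it has an $M$-segregator of size at most $s$,
where $M = N^{o(1)}$ and $s \lesssim N/(\log\log T)^{1/(8k+2)}$ are easily computed.

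In the existential phase, guess the following.
\begin{enumerate}
\item The state and the head positions at the start of each epoch and at the end of the last one.
Check that they begin with the initial configuration and end in an accepting state,
and that the windows move by at most one block at a time.
These guesses determine a graph $G$.
\item A set $J$ of at most $s$ epochs.
\item The contents of the windows at the end of each epoch in $J$.
\end{enumerate}

In the universal phase, choose an epoch $j$.
Compute the set $A$ of its ancestors in $G - (J \setminus \{j\})$, and reject if $|A| > (2k+1)M+1$.
Simulate the epochs of $A$ in increasing order, starting each from its guessed state and head positions.
Every block needed comes from an earlier epoch of $A$, from the guessed contents for an earlier epoch of $J$, or from the initial tapes.
Accept if the state and the head positions at the end of epoch $j$ agree with the guesses,
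and so do the window contents when $j \in J$.

If the machine accepts, then the true values, together with a segregator, pass all the tests.
Conversely, the test of $j$ relies only on guesses about times up to the start of epoch $j$.
So if all tests pass, then by induction on $j$ all guesses are true, and the machine accepts.

The computations on the graph take time polynomial in $N$ and $\log T$, which is $T^{o(1)}$.
Guessing the contents takes time $O(sb)$.
One pass over the input and the guessed contents collects the $O(M)$ blocks that are needed, in time $O(n+sb+Mb)$.
Each simulated epoch then fetches its blocks from a store of $O(M)$ blocks,
so the simulation takes time $O(M^2 b) = O(T/\sqrt{N})$.
The total is $O(n+T/(\log\log T)^{1/(8k+2)})$.
\end{proof}

\end{document}
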